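\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}
\title{Colored TASEP with Color-Dependent Rates:\\ Stationary Measures, Limit Shapes, and Local Statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stationary measures are known explicitly for many colored particle systems. They are expected to be the only stationary measures with their densities, and to describe the local state of the system started far from equilibrium. The usual proofs of such statements need a monotone coupling or product stationary measures.

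We prove these statements for the colored TASEP on $\Z$ in which color $a$ overtakes color $b<a$ at rate $u_a-v_b$. This family includes the two-species TASEP with arbitrary rates and the Lam--Williams process. In general it is not attractive, and its stationary measures are not product measures. For each vector $\rho$ of positive densities we construct a stationary renewal measure $\mu_\rho$ from the Yang--Baxter equation. We show that the process converges to $\mu_\rho$ from every configuration with these densities. This classifies the translation invariant stationary measures.

For macroscopic initial profiles in which all colors are present everywhere, we find the limit shape at all times through an $n$-component Hopf--Lax formula. At each point where the limit shape is differentiable with positive slope $\rho$, the configuration converges in law to $\mu_\rho$, without averaging in space or time.
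\end{abstract}

\section{Introduction}

\subsection{Background}

Stationary measures of colored exclusion processes can be built from queues in tandem, as in Ferrari--Martin \cite{FM} and Martin \cite{Mar}. Aggarwal--Nicoletti--Petrov \cite{ANP} derived such constructions for several models from the Yang--Baxter equation. They also carried the measures from the ring to the line and computed their currents. Three questions decide what such measures say about the dynamics. Are they the only stationary measures with given densities? Do their currents govern the motion on large scales? Are they the local limits of the process out of equilibrium?

For one color, these questions were answered by Liggett \cite{Lig}, Rezakhanlou \cite{Rez}, and Bahadoran--Mountford \cite{BM} for exclusion processes, and by Aggarwal \cite{Agg} for the stochastic six-vertex model. All these works use monotone couplings. The models of \cite{ANP} inherit such couplings, because merging consecutive colors leads to a model of the same kind. For the same reason, their macroscopic equations split into scalar ones.

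We answer the three questions for an integrable family in which colors cannot be merged. Fix $n\ge2$ and real numbers $u_1,\dots,u_n$, $v_0,\dots,v_{n-1}$ such that $u_a>v_b$ whenever $a>b$. Each site of $\Z$ carries one particle of a color from $\{0,\dots,n\}$, and neighboring particles swap as follows:
\begin{equation}\label{rates}
(a,b)\longrightarrow(b,a)\qquad\text{at rate }u_a-v_b,\qquad a>b.
\end{equation}
The choice $u_a=1$, $v_b=0$ gives the usual colored TASEP. Taking $v_b=0$ with general $u_a$ gives the process of Lam--Williams \cite{LW}. For $n=2$ the three rates are arbitrary, and we get the two-species TASEP of \cite{Mal,AHR}. The full family is due to Cantini \cite{Can}.

\subsection{Main results and methods}

We encode the process by the height function $h(i,\tau)\in\Z^{n+1}$. Its $c$-th coordinate increases by one from $i-1$ to $i$ if site $i$ has color $c$, and stays constant otherwise. We normalize it by $\sum_ch_c(i,\tau)=i$. A swap at the bond $(i,i+1)$ changes only $h(i,\cdot)$. A particle of color $c$ at site $i$ has the \emph{label} $h_c(i,\tau)$, which does not change in time. For $1\le m\le n$ and $d\in\R^{n+1}$, set
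\begin{equation}\label{ell}
I_m=\Bigl(\max_{b<m}v_b,\ \min_{a\ge m}u_a\Bigr),\qquad
\ell_m(z;d)=\sum_{a\ge m}\frac{d_a}{u_a-z}-\sum_{b<m}\frac{d_b}{z-v_b},\quad z\in I_m.
\end{equation}
Our results hold for all rates \eqref{rates}.
\begin{itemize}
\item \emph{Stationary measures} (Theorem \ref{thm:local} and Corollary \ref{cor:class}). For each probability vector $\rho$ with positive entries, there is a translation invariant stationary measure $\mu_\rho$ with densities $\rho$. Under $\mu_\rho$, the occurrences of the word $(n-1,\dots,2,1)$ cut the configuration into independent blocks, whose weights are given by divided differences. The process converges in law to $\mu_\rho$ from every configuration with densities $\rho$ at $\pm\infty$.

\item \emph{Limit shapes} (Theorems \ref{thm:shape} and \ref{thm:pde}). Suppose that $L^{-1}h(\lfloor Ly\rfloor,0)\to H(y)$, with all $H_c$ strictly increasing. Then $L^{-1}h(\lfloor Lx\rfloor,Lt)$ converges to $\HH(x,t)=(H_c(\xi_c))_{c=0}^n$, where $\xi_0\ge\dots\ge\xi_n$ is the unique solution of
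\[
\sum_cH_c(\xi_c)=x,\qquad
\max_{\xi_m\le y\le\xi_{m-1}}\ \inf_{z\in I_m}\ \ell_m\Bigl(z;\bigl(H_c(y)-H_c(\xi_c)\bigr)_{c=0}^n\Bigr)=t,\quad 1\le m\le n.
\]
If the initial densities are bounded below, then $\partial_x\HH$ solves a system of $n$ conservation laws and satisfies Oleinik's entropy condition.

\item \emph{Local statistics} (Theorem \ref{thm:local}). If $\HH$ is differentiable at $(x,t)$, $t>0$, and $\rho=\partial_x\HH(x,t)$ is positive, then the configuration at time $Lt$ seen from $\lfloor Lx\rfloor$ converges in law to $\mu_\rho$.
\end{itemize}

The proof has three steps.
\begin{enumerate}
\item The Yang--Baxter equation forces the stationary weights on the ring to vanish at special values of the spectral parameters. Counting these zeros shows that the weights factorize at each occurrence of $(n-1,\dots,1)$.

\item Call the colors $\ge m$ high and the others low. If only swaps of a high and a low color were allowed, we would have queues in tandem. Every other swap exchanges two servers with an empty queue between them, or two consecutive waiting customers. This does not affect the law of the completion time. We obtain two opposite stochastic inequalities with last passage percolation, and together they determine the limit shape.

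\item We iterate these inequalities from the macroscopic scale down to the lattice scale. This shows that every local limit has the expected densities and many renewal points. An entropy argument then identifies the limit.
\end{enumerate}

\subsection{Related work}

On the ring, the stationary distribution of the Lam--Williams process is given by weighted multiline queues, as conjectured by Ayyer--Linusson \cite{AL} and proved by Arita--Mallick \cite{AM}. For general rates, Cantini \cite{Can} introduced spectral parameters and obtained product formulas for certain configurations. Renewal properties were known for two species \cite{DJLS,Mal} and for equal rates \cite{FM}. With equal rates, uniqueness of translation invariant stationary measures follows from coupling, see Ferrari--Kipnis--Saada \cite{FKS}.

Cantini--Zahra \cite{CZ} studied the conservation laws for $n=2$ and took the hydrodynamic limit as a working hypothesis. We prove this hypothesis for initial densities bounded below. When $u_c=v_c$ for $0<c<n$, product measures are stationary, and the equations are those analyzed by Sch\"utz--Zahra \cite{SZ}. In that case the relative entropy method applies until the first shock, see T\'oth--Valk\'o \cite{TV}. Fritz--T\'oth \cite{FT} went past shocks for one such model, along subsequences, after adding a symmetric stirring whose rate diverges. Our use of a variational formula in place of entropy estimates follows Sepp\"al\"ainen \cite{Sep}.

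All our results concern totally asymmetric dynamics. They do not settle the uniqueness questions for the $q$-deformed models raised in \cite[Section 7]{ANP}.

\subsection{Outline}

Section \ref{sec:ring} proves the factorization on the ring. Section \ref{sec:queues} contains the comparison with queues, and Section \ref{sec:shape} derives the limit shape from it. Section \ref{sec:local} treats stationary measures and local statistics.

Throughout, $R$ is the largest rate in \eqref{rates}, $|d|=\sum_c|d_c|$, and inequalities between vectors are coordinatewise. Constants $C$ may change from line to line. An event holds \emph{with overwhelming probability} in $L$ if its complement has probability $O(L^{-k})$ for every $k$.

\section{Weights on the ring from the Yang--Baxter equation}\label{sec:ring}

In this section we recall Cantini's deformation of the stationary distribution on the ring and prove that it factorizes. A \emph{word} is a finite sequence of colors. Two adjacent letters $(a,b)$ form a \emph{descent} if $a>b$, and an \emph{ascent} if $a<b$.

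\subsection{Exchange relations}

Let $\check R_i(\zeta,\zeta')$ be the formal Markov matrix which swaps a descent $(a,b)$ at the bond $(i,i+1)$ with probability $\kappa$ and does nothing otherwise, where
\[
\kappa=\frac{(u_a-v_b)(\zeta-\zeta')}{(\zeta-v_b)(u_a-\zeta')},\qquad
1-\kappa=\frac{(u_a-\zeta)(\zeta'-v_b)}{(\zeta-v_b)(u_a-\zeta')}.
\]
These matrices satisfy $\check R_i(\zeta,\zeta')\check R_i(\zeta',\zeta)=\mathrm{Id}$ and the Yang--Baxter equation
\begin{equation}\label{ybe}
\check R_1(\zeta_1,\zeta_2)\check R_2(\zeta_1,\zeta_3)\check R_1(\zeta_2,\zeta_3)
=\check R_2(\zeta_2,\zeta_3)\check R_1(\zeta_1,\zeta_3)\check R_2(\zeta_1,\zeta_2).
\end{equation}
This is due to \cite{Can}, and is a direct check on words of length three.

Fix a ring with $M$ sites and a sector in which every color is present. The \emph{exchange relations} for a row vector $\psi=(\psi_w(\zeta_1,\dots,\zeta_M))_w$ say that multiplying it by $\check R_i(\zeta_i,\zeta_{i+1})$ exchanges $\zeta_i$ and $\zeta_{i+1}$, for each $i$ modulo $M$. Displaying only the two sites involved, this means that $\psi_{aa}$ is symmetric and
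\begin{equation}\label{exch}
\psi_{ab}(\zeta',\zeta)=(1-\kappa)\,\psi_{ab}(\zeta,\zeta'),\qquad
\psi_{ba}(\zeta',\zeta)=\psi_{ba}(\zeta,\zeta')+\kappa\,\psi_{ab}(\zeta,\zeta'),\qquad a>b.
\end{equation}
In particular,
\begin{equation}\label{dd}
\psi_{ab}(\zeta,\zeta')=\frac{(\zeta-v_b)(u_a-\zeta')}{u_a-v_b}\cdot
\frac{\psi_{ba}(\zeta',\zeta)-\psi_{ba}(\zeta,\zeta')}{\zeta-\zeta'}.
\end{equation}
Let $w^\circ$ be the weakly decreasing word of the sector, and put
\[
\varphi_c(\zeta)=\prod_{b<c}(\zeta-v_b)\prod_{a>c}(\zeta-u_a),\qquad \varphi_w=\prod_i\varphi_{w_i}(\zeta_i).
\]

\begin{proposition}[\cite{Can}]\label{prop:psi}
The exchange relations have a rotation invariant solution with $\psi_{w^\circ}=\varphi_{w^\circ}$, whose components are polynomials of degree at most $n$ in each variable. The coefficients $\psi^0_w$ of $\prod_i\zeta_i^n$ are positive and proportional to the stationary distribution of \eqref{rates} on the ring.
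\end{proposition}

\begin{proof}
Consider the map which multiplies a rational vector function by $\check R_i(\zeta_i,\zeta_{i+1})$ and then exchanges $\zeta_i,\zeta_{i+1}$. By \eqref{ybe}, these maps and the rotation generate an action of the extended affine symmetric group. Its normal subgroup $\Z^M$ does not move the variables, so it acts by commuting matrices with row sums one. One of them carries $\zeta_1$ around the ring: it is a sweep through $M-1$ bonds followed by a rotation. If $\zeta_1$ is large and the other variables are slightly larger, this is an irreducible Markov matrix. Hence it has a unique rational fixed vector of total mass one, and no component of this vector is zero. By uniqueness, the vector is fixed by $\Z^M$, and then by the whole group.

The exchange relations show that $\psi_{w^\circ}/\varphi_{w^\circ}$ is symmetric, so we may divide the solution by it. Every configuration can reach $w^\circ$ under the dynamics. Therefore, every $\psi_w$ is obtained from $\varphi_{w^\circ}$ by operations \eqref{dd}, and these preserve polynomials of degree at most $n$ in each variable.

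Finally, expand $\psi_w\prod_i\zeta_i^{-n}=\psi_w^0+\sum_i\psi_w^{(i)}/\zeta_i+\cdots$. To first order, $\kappa=(u_a-v_b)(1/\zeta-1/\zeta')$. So the generator of swaps at the bond $(i,i+1)$ maps $\psi^0$ to $\psi^{(i+1)}-\psi^{(i)}$, and the sum over $i$ vanishes. Since $\psi^0_{w^\circ}=1$, irreducibility gives positivity.
\end{proof}

\subsection{Factorization}

\begin{lemma}\label{lem:unit}
If every descent of the cyclic word $w$ has the form $(c+1,c)$, then $\psi_w=\varphi_w$.
\end{lemma}

\begin{proof}
By \eqref{dd}, $\psi_w$ is continuous in the parameters $u_a,v_b$, so we may assume that they are distinct.

First let $w$ be any configuration. Suppose that $w_i>b$ and that the first letter $\le b$ to the right of $i$ equals $b$. We claim that $\psi_w=0$ at $\zeta_i=v_b$. Put $\zeta'=v_b$ in the exchange relations at the bond $(i,i+1)$. If $w_{i+1}=b$, then $\kappa=1$ and the claim follows. Otherwise the value in question is a linear combination of values to which the claim applies at site $i+1$, and we use induction. In the same way, $\psi_w=0$ at $\zeta_i=u_a$ if $w_i<a$ and the first letter $\ge a$ to the left of $i$ equals $a$.

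Under the hypothesis of the lemma, these conditions hold for all $b<w_i$ and all $a>w_i$. This gives $n$ zeros in each variable, so $\psi_w=C_w\varphi_w$ for a constant $C_w$.

Now suppose that a letter $b$ is followed by some larger letters and then by another $b$. The claim and \eqref{exch} give $\psi_{ba}(v_b,\zeta)=\psi_{ab}(\zeta,v_b)$. Thus we can carry the first $b$, together with the value $v_b$, up to the second $b$. The resulting word again satisfies the hypothesis. It has the same constant, because $\varphi_b(v_b)\ne0$. By such moves we gather all zeros into one run. The rest of the word then ends with $1$, and we gather all ones there, and so on. We arrive at a rotation of $w^\circ$, so $C_w=1$.
\end{proof}

\begin{definition}\label{def:Psi}
Let $\varpi=(n-1,n-2,\dots,1)$. For any word $w$, let $w^\uparrow$ be its weakly increasing rearrangement. Pass from $w^\uparrow$ to $w$ by turning ascents into descents one at a time, and apply the corresponding operations \eqref{dd} to $\varphi_{w^\uparrow}$. The \emph{weight} $\Psi(w)$ is the coefficient of $\prod_i\zeta_i^n$ in the result.
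\end{definition}

For example, increasing words have weight $1$. For $n=2$, we have $\Psi(2,0)=(u_1+u_2-v_0-v_1)/(u_2-v_0)$. Note that two occurrences of $\varpi$ cannot overlap.

\begin{theorem}\label{thm:factor}
For any words $w_1,\dots,w_k$ such that all colors occur in $w=\varpi w_1\varpi w_2\cdots\varpi w_k$, we have $\psi^0_w=\Psi(w_1)\cdots\Psi(w_k)$. The weights are positive, do not depend on the choices in Definition \ref{def:Psi}, and satisfy
\begin{equation}\label{mult}
\Psi(w\varpi w')=\Psi(w)\Psi(w'),\qquad |\log\Psi(w)|\le C(1+\operatorname{length}w)^C.
\end{equation}
\end{theorem}

\begin{proof}
Lemma \ref{lem:unit} applies to $\varpi w_1^\uparrow\cdots\varpi w_k^\uparrow$. The operations \eqref{dd} inside different blocks act on disjoint sets of variables, which proves the product formula. In particular, $\Psi(w)=\psi^0_{\varpi w\varpi0n}$. This gives positivity, independence of the choices, and multiplicativity.

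If $w'$ is reached from $w$ by one swap on a ring of size $M$, stationarity gives $\psi^0_{w'}\ge\psi^0_w/(CM)$. Any configuration of a sector can be reached from any other in at most $M^C$ swaps. Indeed, by induction on $n$ we can put the colors below $n$ in the required cyclic order, at the cost of at most $M$ swaps for each of their swaps. Then $O(M^2)$ jumps of color $n$ put all particles in place. Comparing with $\psi^0_{w^\circ}=1$ gives the bound.
\end{proof}

\section{Comparison with queues in tandem}\label{sec:queues}

In this section we fix $m$, and call the colors $\ge m$ \emph{high} and the other colors \emph{low}. We compare crossing times in the colored process with last passage times.

\subsection{Sorting times}

Given a word $\omega$, let only adjacent pairs (high, low) swap, at the rates \eqref{rates}. Let $S(\omega)$ be the time at which all low letters precede all high ones. We use the standard representation of $S(\omega)$ by last passage percolation. The high letters, read from right to left, index the rows. The low letters, read from left to right, index the columns. The cells carry independent exponential weights of rates $u_a-v_b$. Each cut of $\omega$ into a prefix and a suffix defines a rectangle, formed by the high letters of the prefix and the low letters of the suffix. Then $S(\omega)$ is the maximum over cuts of the last passage time across this rectangle. An empty rectangle has passage time $0$.

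The first part of the next lemma is a form of Weber's interchangeability of queues \cite{Web}; see also \cite{BEMSS}. Its proof uses the Lascoux--Sch\"utzenberger involution.

\begin{lemma}\label{lem:weber}
The law of $S(\omega)$ does not change when two adjacent high letters, or two adjacent low letters, are exchanged. It decreases stochastically when a letter is deleted or a pair (high, low) is swapped.
\end{lemma}

\begin{proof}
The second statement holds because each new rectangle is obtained from an old one by deleting rows or columns.

For the first, take two adjacent high letters with parameters $u,u'$. The cut between them is dominated by the next cut, so we may discard it. Let $A_j,B_j$ be the weights in the two rows. Then $S(\omega)$ depends on them only through
\[
\Lambda(j,j')=\max_{j\le k\le j'}\,(A_j+\dots+A_k+B_k+\dots+B_{j'}),\qquad j\le j'.
\]
It suffices to show that the joint law of these numbers is symmetric in $u,u'$. By a limit transition, we may take the weights to be geometric. Their joint law is then proportional to $e^{-\varepsilon u\sum A_j-\varepsilon u'\sum B_j}$ times a function of the sums $A_j+B_j$ which does not involve $u,u'$.

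For each column in turn, write $A_j$ closing brackets followed by $B_j$ opening brackets, and match the brackets in the usual way. Then $\Lambda(j,j')$ is the number of brackets in the columns $j,\dots,j'$ minus the number of matched pairs contained in these columns. The unmatched brackets are $r$ closing ones followed by $s$ opening ones. Replace them by $s$ closing ones followed by $r$ opening ones. This keeps the matching. In particular, it creates no adjacent pair ``$()$'' inside a column, so the result again encodes two rows. We obtain an involution which preserves all $\Lambda(j,j')$ and all $A_j+B_j$, and exchanges $\sum A_j$ with $\sum B_j$. This proves the symmetry. Low letters are treated in the same way.
\end{proof}

\subsection{Last passage estimates}

Define
\[
\K_m=\{d\in\R^{n+1}: d_a\ge0\text{ for }a\ge m,\ d_b\le0\text{ for }b<m\},\qquad G_m(d)=\inf_{z\in I_m}\ell_m(z;d),\quad d\in\K_m.
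\]
Each coefficient of the linear form $\ell_m(z;\cdot)$ has absolute value at least $1/R$, and its derivative in $z$ is at least $1/R^2$. For $0\ne d\in\K_m$, the function $\ell_m(\cdot\,;d)$ is positive and strictly convex. In the interior of $\K_m$, it has a unique minimizer $z\in I_m$, and $G_m$ is smooth with gradient $\ell_m(z;\cdot)$. Moving $z$ a fraction $\lambda$ of the way to the midpoint of $I_m$ and using convexity, we get
\begin{equation}\label{holder}
G_m(d')\le G_m(d)+C\lambda|d|+C\lambda^{-1}|d-d'|,\qquad d,d'\in\K_m,\quad 0<\lambda\le1.
\end{equation}
In particular, $G_m$ is continuous on $\K_m$.

For an integer vector $d\in\K_m$, let $T(d)$ be the passage time across a rectangle with $|d_c|$ rows or columns of color $c$. By Lemma \ref{lem:weber}, its law does not depend on their order. It is known that $G_m$ is the corresponding shape function \cite{Emr}. We need the following error bound.

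\begin{lemma}\label{lem:lpp}
Fix $C_0,\delta>0$. Uniformly in $|d|\le C_0L$, with overwhelming probability $T(d)\le G_m(d)+L^{0.505}$. If also $\min_c|d_c|\ge\delta L$, then with overwhelming probability $T(d)\ge G_m(d)-L^{0.505}$.
\end{lemma}

\begin{proof}
The passage time is a convex $\sqrt{|d|}$-Lipschitz function of the weights. Truncating the weights at $(\log L)^2$ and applying Talagrand's inequality \cite{Tal}, we get $|T(d)-\E T(d)|\le L^{0.501}$ with overwhelming probability.

Let $\min_c|d_c|\ge\delta L$. We show that $L^{-1/3}(T(d)-G_m(d))$ is tight, which gives both bounds in this case. By \cite[Theorem 3]{BP}, $\Prob(T(d)\le\theta)$ is the Fredholm determinant $\det(1-\mathsf K)$ on $L^2(\theta,\infty)$, where
\[
\mathsf K(x,y)=\frac1{(2\pi\mathbf i)^2}\oint\!\!\oint\frac{F(\zeta)e^{-x\zeta}}{F(\zeta')e^{-y\zeta'}}\,\frac{d\zeta\,d\zeta'}{\zeta'-\zeta},\qquad
F(\zeta)=\frac{\prod_{b<m}(\zeta-v_b)^{|d_b|}}{\prod_{a\ge m}(u_a-\zeta)^{d_a}}.
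\]
Here $\zeta$ encircles the $u_a$, and $\zeta'$ encircles the $v_b$. Let $z$ be the minimizer for $d$. Write $\beta_c=u_c$ for high $c$ and $\beta_c=v_c$ for low $c$. The function $\Phi(\zeta)=\log F(\zeta)-G_m(d)\zeta$ satisfies $\Phi'(\zeta)=\ell_m(\zeta;d)-\ell_m(z;d)$. So it has a double critical point at $z$, and $\sigma^3=\Phi'''(z)/2$ is of order $L$. On the rays $\zeta=z+re^{\pm\mathbf i\pi/4}$, one computes
\[
\frac{d}{dr}\operatorname{Re}\Phi(\zeta)=-\frac{r^2}{\sqrt2}\sum_c\frac{|d_c|}{|\beta_c-z|\,|\beta_c-\zeta|^2}\le-\frac{Lr^2}{C(1+r^2)}.
\]
On the rays at the angles $\pm3\pi/4$, the same formula holds with the opposite sign. Deform the two contours to these rays, keeping them at a distance of order $1/\sigma$ to the right and to the left of $z$, respectively. Substitute $x=G_m(d)+\sigma x'$, $y=G_m(d)+\sigma y'$, and conjugate by $e^{zx}$. The rescaled kernel converges to the Airy kernel, and is $O(e^{-(x'+y')/C})$ for $x',y'$ bounded below. By Hadamard's bound, $(T(d)-G_m(d))/\sigma$ converges to the Tracy--Widom law, and so it is tight.

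For general $d$, it remains to see that $\E T(d)\le G_m(d)$. The time $T(kd)$ dominates a sum of $k$ independent copies of $T(d)$. Add $\lceil\delta k\rceil$ rows or columns of each color, apply the previous case as $k\to\infty$, and let $\delta\to0$.
\end{proof}

\subsection{Two stochastic inequalities}

We return to the process \eqref{rates} on $\Z$, started from any configuration.

\begin{proposition}\label{prop:compare}
\begin{enumerate}
\item Choose finitely many particles, and let $\omega$ be the word they form initially. The time at which all chosen low particles lie to the left of all chosen high ones is stochastically at least $S(\omega)$.
\item Tag one particle of each color. Let $A$ be the position of the rightmost tagged high particle, let $B$ be that of the leftmost tagged low particle, and assume that initially $A<B$. Form a word $\omega$ from the following particles: the high particles to the left of $B$ which lie weakly to the right of the tagged particle of their color, and the low particles to the right of $A$ which lie weakly to the left of the tagged particle of their color. Then the first time at which $A>B$ is stochastically at most $S(\omega)$.
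\end{enumerate}
\end{proposition}

\begin{proof}
Let $F(\omega,\theta)=\Prob(S(\omega)>\theta)$. Call an adjacent pair (high, low) in $\omega$ a \emph{corner}. The backward equation reads
\begin{equation}\label{backward}
\partial_\theta F(\omega,\theta)=\sum_{\text{corners }(a,b)}(u_a-v_b)\bigl(F(\omega^{\mathrm{swapped}},\theta)-F(\omega,\theta)\bigr).
\end{equation}
By Lemma \ref{lem:weber}, every term is nonpositive. Also, $F(\omega,0)$ is the indicator that $\omega$ has a corner.

For the first part, let $\omega_\tau$ be the word formed by the chosen particles at time $\tau$. A swap in the process can leave $\omega_\tau$ unchanged, exchange two adjacent letters of the same class, or swap a corner. Only the last possibility changes $F$. A corner is swapped at its rate in \eqref{backward} if its two particles are neighbors on $\Z$, and at rate zero otherwise. Hence $F(\omega_\tau,\theta-\tau)$ is a submartingale. Comparing $\tau=0$ with $\tau=\theta$ gives the claim.

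For the second part, define $\omega_\tau$ by the rule in the statement as long as $A<B$. Replace $F$ by zero once $A>B$; this event is irreversible. The word $\omega_\tau$ consists of some high letters, then the whole configuration on $[A,B]$, then some low letters. So its corners are exactly the pairs (high, low) of neighbors in $[A,B]$, and each is swapped at its full rate. If the corner touches $A$ or $B$, the swap also deletes a letter or leads to $A>B$. Either outcome decreases $F$ further. A swap (high, low) outside $[A,B]$ does not change $\omega_\tau$. A swap within one class does not change the set of particles in $\omega_\tau$, and at most exchanges two adjacent letters of that class. Hence $F(\omega_\tau,\theta-\tau)$ is a supermartingale, and the claim follows.
\end{proof}

\section{Limit shapes}\label{sec:shape}

Throughout this section, $H\colon\R\to\R^{n+1}$ has strictly increasing coordinates and $\sum_cH_c(y)=y$. We first study the variational problem, then prove convergence, and finally identify the differential equations.

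\subsection{The variational problem}

For $\xi=(\xi_0\ge\dots\ge\xi_n)$, put $p=p(\xi)=(H_c(\xi_c))_{c=0}^n$. We call $[\xi_m,\xi_{m-1}]$ the $m$-th \emph{window}. It is the set of $y$ with $H(y)-p\in\K_m$. Define
\[
U_m(\xi)=\max_{\xi_m\le y\le\xi_{m-1}}G_m\bigl(H(y)-p\bigr).
\]

\begin{lemma}\label{lem:quad}
Let $k\in\{m,m+1\}$ and $e,\delta\ge0$, with $\delta_m=0$ if $k=m+1$. If $d,d-\delta\in\K_k$ and $d+e,d+e-\delta\in\K_m$, then
\[
G_k(d-\delta)+G_m(d+e)\le G_k(d)+G_m(d+e-\delta).
\]
\end{lemma}

\begin{proof}
Take $z\in I_k$ and $z'\in I_m$. We must bound the left side by $Q=\ell_k(z;d)+\ell_m(z';d+e-\delta)$. If $z'\le z$, then
\[
\ell_k(z;d-\delta)+\ell_m(z';d+e)-Q=\ell_m(z';\delta)-\ell_k(z;\delta)\le0.
\]
If $z<z'$, then both points lie in $I_k\cap I_m$, because the endpoints of $I_m$ increase weakly with $m$. In this case
\[
\ell_k(z';d-\delta)+\ell_m(z;d+e)-Q=\bigl[\ell_k(\cdot\,;d)-\ell_m(\cdot\,;d+e)\bigr]_z^{z'}.
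\]
A color with the same coefficient in $\ell_k$ and $\ell_m$ contributes at most zero, since $e\ge0$. If $k=m+1$, so does the color $m$, since $d_m\le0\le d_m+e_m$.
\end{proof}

The next proof is modeled on the argument for uniqueness of prices under gross substitutes.

\begin{proposition}\label{prop:stab}
For any $\xi,\xi'$, with $p=p(\xi)$ and $p'=p(\xi')$, we have
\[
|p-p'|\le\Bigl|\sum_c(p_c-p'_c)\Bigr|+2R\sum_{m=1}^n|U_m(\xi)-U_m(\xi')|.
\]
\end{proposition}

\begin{proof}
Set $U_0=U_{n+1}=0$ and $D_m=U_{m+1}-U_m$, so that $\sum_{m=0}^nD_m=0$. We claim that if $\xi\le\xi'$ and $\xi_m=\xi'_m$, then
\begin{equation}\label{mono}
D_m(\xi')\le D_m(\xi)-R^{-1}|p'-p|\,\mathbf 1_{m=0}.
\end{equation}
For $m=0$, passing from $\xi$ to $\xi'$ shrinks the first window and lowers $G_1(H(y)-p)$ by at least $|p'-p|/R$. For $m=n$, it enlarges the last window and raises $G_n(H(y)-p)$. For $0<m<n$, let $y$ be a maximizer for $U_{m+1}(\xi')$, and $y'$ one for $U_m(\xi)$. Then $y\le\xi_m\le y'$, and each of these points lies in its window for both $\xi$ and $\xi'$. Lemma \ref{lem:quad} with $d=H(y)-p$, $e=H(y')-H(y)$, and $\delta=p'-p$ gives $U_{m+1}(\xi')+U_m(\xi)\le U_{m+1}(\xi)+U_m(\xi')$. This proves \eqref{mono}.

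For general $\xi,\xi'$, let $A=\{c:\xi_c'>\xi_c\}$. By symmetry we may assume that $0\notin A$. Let $\xi''$ be the coordinatewise maximum of $\xi$ and $\xi'$. Apply \eqref{mono} to $(\xi,\xi'')$ for $m\notin A$, and to $(\xi',\xi'')$ for $m\in A$. Summing over $m$, we get
\[
R^{-1}\sum_{c\in A}(p'_c-p_c)\le\sum_{m\in A}\bigl(D_m(\xi')-D_m(\xi)\bigr)\le\sum_m|U_m(\xi')-U_m(\xi)|.
\]
It remains to note that $|p-p'|=2\sum_{c\in A}(p_c'-p_c)-\sum_c(p'_c-p_c)$.
\end{proof}

A point $y\in[\xi_n,\xi_0]$ may lie in several windows. Their indices form an interval $[k,l]$, and $d=H(y)-p$ has $d_c=0$ for $k\le c<l$. So $f(z)=\ell_m(z;d)$ is the same rational function for all $m\in[k,l]$. It is convex on $(\inf I_k,\sup I_l)$.

\begin{lemma}\label{lem:shared}
If $d\neq0$, then $\max_{k\le m\le l}G_m(d)$ is attained at $m=k$ with $y<\xi_{k-1}$, or at $m=l$ with $y>\xi_l$.
\end{lemma}

\begin{proof}
If $\xi_n<y<\xi_0$, then $\xi_l<y<\xi_{k-1}$. A sublevel set of $f$ which meets $I_k$ and $I_l$ is an interval, so it meets every $I_m$ with $k\le m\le l$. If $y=\xi_0$, then $d\ge0$ and $y>\xi_l$. The function $f$ is increasing, so the maximum is at $l$. The case $y=\xi_n$ is symmetric.
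\end{proof}

\subsection{Convergence}

Fix $K_0\ge1$ and let $K=2K_0(1+2R)$.

\begin{proposition}\label{prop:micro}
There is a sequence $\delta_L\to0$ with the following property. Suppose that initially each color is present in both $[-KL,-KL/2]$ and $[KL/2,KL]$. Then with overwhelming probability, uniformly in the initial configuration, the following holds for all $m$, all $|i|,\tau\le K_0L$, and $P=h(i,\tau)$.
\begin{enumerate}
\item[(a)] For each $c$, the particles of color $c$ with labels $P_c$ and $P_c+1$ start in $[-KL,KL]$.
\item[(b)] There is $j$ such that $d=h(j,0)-P\in\K_m$ and $G_m(d)\ge\tau-L^{0.51}$.
\item[(c)] If $d=h(j,0)-P\in\K_m$ and $\min_c|d_c|\ge\delta_LL$, then $G_m(d)\le\tau+L^{0.51}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each particle jumps in each direction at rate at most $R$, which gives (a). There are then only polynomially many possible pairs $(P,j)$, so we may treat them one at a time.

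For (b), tag the labels $P_a$ for high colors $a$, and $P_b+1$ for low colors $b$. If $h(i,\tau)=P$, then $A<B$ at time $\tau$, and hence also initially. At time zero, $A\le j<B$ is equivalent to $h(j,0)-P\in\K_m$. For the word in the second part of Proposition \ref{prop:compare}, only the cuts at these $j$ matter. The rectangle of such a cut has $|h_c(j,0)-P_c|+1$ rows or columns of color $c$. Now (b) follows from Lemma \ref{lem:lpp} and \eqref{holder} with $\lambda=L^{-1/2}$.

For (c), choose the high particles with labels in $(P_a,h_a(j,0)]$ and the low particles with labels in $(h_b(j,0),P_b]$. Initially the former lie weakly to the left of $j$, and the latter to its right. So the sorting time of their word is $T(d)$. If $h(i,\tau)=P$, then at time $\tau$ the former lie to the right of $i$, and the latter weakly to its left. The first part of Proposition \ref{prop:compare} and Lemma \ref{lem:lpp} give (c) with any fixed $\delta$ in place of $\delta_L$. A diagonal argument finishes the proof.
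\end{proof}

We call the event in Proposition \ref{prop:micro} the \emph{good event}. From now on we consider deterministic initial conditions depending on $L$ such that
\begin{equation}\label{init}
L^{-1}h(\lfloor Ly\rfloor,0)\to H(y),\qquad y\in\R.
\end{equation}
Random initial conditions for which \eqref{init} holds in probability are covered by conditioning.

\begin{theorem}\label{thm:shape}
For every $x\in\R$ and $t\ge0$, the system
\begin{equation}\label{system}
U_1(\xi)=\dots=U_n(\xi)=t,\qquad\sum_cH_c(\xi_c)=x
\end{equation}
has a unique solution, and $\HH(x,t)=p(\xi)$ is Lipschitz. Under \eqref{init}, $L^{-1}h(\lfloor Lx\rfloor,Lt)\to\HH(x,t)$ in probability, uniformly on compact sets.
\end{theorem}

\begin{proof}
For each $L$ in a sequence tending to infinity, take a realization in the good event and a point $(i,\tau)$, with $(i,\tau)/L\to(x,t)$. Let $P=h(i,\tau)$. By (a), along a subsequence $P_c/L\to p_c=H_c(\xi_c)$ for some $\xi_c\in[-K,K]$. Since $H_c$ is strictly increasing, the particles of color $c$ with labels $P_c$ and $P_c+1$ start at $L\xi_c+o(L)$.

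Let $a>b$. At time $\tau$, the particle of color $a$ with label $P_a$ lies to the left of the particle of color $b$ with label $P_b+1$. Lower colors never overtake higher ones, so this was also true initially. Hence $\xi_0\ge\dots\ge\xi_n$.

Clearly $\sum_cp_c=x$. Property (b) gives $U_m(\xi)\ge t$. Property (c) and continuity give $U_m(\xi)\le t$ if the $m$-th window has positive length. Lemma \ref{lem:shared} extends this inequality to the other windows. Thus $\xi$ solves \eqref{system}.

Uniqueness and the Lipschitz property follow from Proposition \ref{prop:stab}. Since the realizations and the points were arbitrary, the convergence is uniform on the good events.
\end{proof}

\begin{remark}
Some assumption like strict monotonicity of $H$ is necessary. If a color has density zero, a single slow particle of this color can change the currents of the other colors \cite{Mal,CZ}. Then $H$ does not determine the limit.
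\end{remark}

\subsection{Conservation laws}

Call a probability vector $\rho$ \emph{admissible} if each equation $\ell_m(z;\rho)=0$ has a root $z_m(\rho)\in I_m$. The root is unique by monotonicity. Every positive $\rho$ is admissible, and every admissible $\rho$ has $\rho_0,\rho_n>0$.

\begin{lemma}\label{lem:basis}
For admissible $\rho$ we have $z_m\le z_{m+1}$, with equality if and only if $\rho_m=0$. The $n+1$ linear forms $\ell_m(z_m;d)$ and $\sum_cd_c$ are linearly independent.
\end{lemma}

\begin{proof}
Let $g(z)$ be $\ell_m(z;\rho)$ without the term of color $m$. It is strictly increasing on $(\inf I_m,\sup I_{m+1})$, and $g(z_m)=-\rho_m/(u_m-z_m)$, $g(z_{m+1})=\rho_m/(z_{m+1}-v_m)$. This proves the first claim.

Put $\ell_0=\ell_{n+1}=0$. For $0\le c,m\le n$, let $Q_{cm}$ be the coefficient of $d_c$ in $\ell_{m+1}(z_{m+1};d)-\ell_m(z_m;d)$. The rows of $Q$ sum to zero, its off-diagonal entries are nonnegative, and $Q_{c0}>0$ for $c>0$. So $Q$ is a Markov generator with one closed class, and its left kernel is spanned by a probability vector. A vector annihilated by all our forms lies in this kernel and has sum zero, so it vanishes.
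\end{proof}

Therefore $\rho$ is determined by $z_1,\dots,z_n$, and we may define the \emph{current} $J=J(\rho)\in\R^{n+1}$ by
\begin{equation}\label{flux}
\sum_cJ_c=0,\qquad\ell_m\bigl(z_m(\rho);J\bigr)=1,\quad1\le m\le n.
\end{equation}
For $n=2$ these are the currents of \cite{CZ}.

\begin{theorem}\label{thm:pde}
Suppose that all $H'_c$ are bounded below by a positive constant. Let $z_m^-$ and $z_m^+$ be the essential infimum and supremum of $z_m(H')$. Wherever $\rho=\partial_x\HH$ exists and $t>0$, it is admissible and $z_m(\rho)\in[z_m^-,z_m^+]$. At the points where $\HH$ is differentiable, $\partial_t\HH=-J(\rho)$. Thus $\partial_t\rho+\partial_xJ(\rho)=0$ in the weak sense. Moreover,
\begin{equation}\label{oleinik}
z_m(\rho(x',t))-z_m(\rho(x,t))\le C(x'-x)/t,\qquad x<x'.
\end{equation}
\end{theorem}

\begin{proof}
Let $\xi$ solve \eqref{system} with $t>0$, and let $y$ be a maximizer for $U_m(\xi)$. Define $d$, $[k,l]$, and $f$ as before Lemma \ref{lem:shared}. Note that $z_j^\pm\in I_j$ increase weakly with $j$.

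\smallskip\noindent\textbf{Step 1.}
We show that $\xi_l<y<\xi_{k-1}$, and that $f$ attains the minimum value $t$ at a point $z\in[z_l^-,z_k^+]$.

Suppose that $G_k(d)=t$ and $y<\xi_{k-1}$. Then $f'(z_k^+)\ge0$. Otherwise, for $y'$ slightly larger than $y$, the minimizer $z'$ for $H(y')-p$ would exceed $z_k^+$, and we would have
\[
G_k(H(y')-p)=f(z')+\int_y^{y'}\ell_k(z';H')>t.
\]
In the same way, $G_l(d)=t$ and $y>\xi_l$ imply $f'(z_l^-)\le0$.

By Lemma \ref{lem:shared}, one of these two hypotheses holds, say the first. Since $f'(z_k^+)\ge0$, the vector $d$ has a positive entry, so $y>\xi_l$. Also $\inf f=G_k(d)=t$, so $G_l(d)=t$. Thus both hypotheses hold, and the claim follows. In particular, $z\in[z_j^-,z_j^+]$ for all $j\in[k,l]$.

\smallskip\noindent\textbf{Step 2.}
Let $(x',t')$ be close to $(x,t)$, and put $\Delta=\HH(x',t')-p$. By Step 1, $y$ lies in the $j$-th window for $(x',t')$, for some $j\in[k,l]$. The minimizer $z'$ of $\ell_j(\cdot\,;d-\Delta)$ tends to $z$ as $\Delta\to0$, and
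\[
t'\ge\ell_j(z';d-\Delta)\ge\ell_m(z';d-\Delta)\ge t-\ell_m(z;\Delta)+o(|\Delta|).
\]
The middle inequality holds because the terms in which the two forms differ are nonnegative on the left and nonpositive on the right. Taking displacements of both signs, we obtain $\ell_m(z;\partial_x\HH)=0$ and $\ell_m(z;-\partial_t\HH)=1$ whenever these derivatives exist. So $z=z_m(\rho)$ for every choice of the maximizer $y$, and $-\partial_t\HH$ satisfies \eqref{flux}.

\smallskip\noindent\textbf{Step 3.}
Let $t'=t$ and $x'>x$, so that $\Delta\ge0$ and $|\Delta|=x'-x$. Let $y'$ be a maximizer for $(x',t)$. If $y'<y$, then both points lie in both $m$-th windows, and Lemma \ref{lem:quad} with $k=m$ shows that $y$ is also a maximizer for $(x',t)$. So we may assume that $y'\ge y$. Then $d'=H(y')-p-\Delta\ge d-\Delta$, and $z'=z_m(\rho(x',t))$ satisfies
\[
0=\partial_z\ell_m(z';d')\ge f'(z')-C(x'-x).
\]
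Since $f'(z)=0$ and $f''\ge2f/R^2\ge2t/R^2$ on $I_m$, we get \eqref{oleinik}.
\end{proof}

\begin{corollary}\label{cor:const}
Let $H(y)=\rho y$ with positive $\rho$, and let $J=J(\rho)$. Then $\HH(x,t)=\rho x-Jt$. For $t>0$, the maximum in $U_m$ is attained only at $y=x-\lambda_mt$, where $\lambda_m=\partial_z\ell_m(z_m;J)/\partial_z\ell_m(z_m;\rho)$. The vector $J-\lambda_m\rho$ lies in the interior of $\K_m$.
\end{corollary}

\begin{proof}
Here $z_m^-=z_m^+=z_m(\rho)$, so the densities stay constant. These numbers are distinct, so $k=l=m$ in Step 1 above, and $y$ is interior to its window. The equation $f'(z_m)=0$ determines $y$.
\end{proof}

\begin{remark}
Differentiating \eqref{flux} shows that $\ell_m(z_m;\cdot)$ is a left eigenvector of the Jacobian of $J$, with eigenvalue $\lambda_m$. Corollary \ref{cor:const} gives $J_{m-1}/\rho_{m-1}<\lambda_m<J_m/\rho_m$. So the system is strictly hyperbolic at positive densities. Its Riemann invariants $z_m$ have flat level sets, that is, it is of Temple class. Inequality \eqref{oleinik} is the entropy condition used for such systems by Bressan--Goatin \cite{BG}. If $z_m^+<z_{m+1}^-$ for all $m$, then all densities stay positive by Lemma \ref{lem:basis}.
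\end{remark}

\section{Stationary measures and local statistics on the line}\label{sec:local}

Fix a positive probability vector $\rho$, and write $z_m=z_m(\rho)$. We show that every local limit with slope $\rho$ belongs to the following class, and then that this class has only one element.

\begin{definition}\label{def:regular}
A probability measure $\nu$ on configurations is \emph{regular} if it is stationary and, for all $\varepsilon,k>0$, as $s\to\infty$,
\begin{gather}
\sup_i\nu\bigl(|h(i+s)-h(i)-s\rho|>\varepsilon s\bigr)\to0,\label{R1}\\
\sup_i\nu\bigl(\varpi\text{ does not occur in }[i,i+s]\bigr)=O(s^{-k}).\label{R2}
\end{gather}
Translation invariance is not assumed.
\end{definition}

\subsection{Regularity of local limits}

The first lemma goes back to Mountford \cite{Mou} and Ram\'irez--Varadhan \cite{RV}.

\begin{lemma}\label{lem:time}
Let $\mathsf P_t$ be the semigroup of the process. For every local function $g$ and every $\theta>0$, we have $\|\mathsf P_{t+\theta}g-\mathsf P_tg\|_\infty\to0$ as $t\to\infty$.
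\end{lemma}

\begin{proof}
Construct the process from marked Poisson clocks of rate $R$ on the bonds. Fix a large $k$. Multiply all rates at time $t-\tau$ by $1+\varepsilon(\tau)$, where $\varepsilon(\tau)=\theta/((k+\tau)\log(1+t/k))$. This turns $\mathsf P_t$ into $\mathsf P_{t+\theta}$. For large $t$, in both systems the final value of $g$ depends only on the clocks in the cone $|i|\le k+3R\tau$, except on an event whose probability tends to zero as $k\to\infty$. The relative entropy of the two clock processes in this cone is at most $C\int_0^t\varepsilon(\tau)^2(k+\tau)\,d\tau=C\theta^2/\log(1+t/k)$. Apply Pinsker's inequality, and let $t\to\infty$ and then $k\to\infty$.
\end{proof}

Take $K_0=1$ in Proposition \ref{prop:micro}. Say that a configuration is \emph{$(\varepsilon,E,s)$-flat} around a site if, for all $m$ and all $i<j$ within distance $Ks$ of this site,
\[
\ell_m\bigl(z_m+\varepsilon;h(j)-h(i)\bigr)\ge-E,\qquad\ell_m\bigl(z_m-\varepsilon;h(j)-h(i)\bigr)\le E.
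\]
For small $\varepsilon$, Lemma \ref{lem:basis} then gives
\begin{equation}\label{flatlin}
|h(j)-h(i)-(j-i)\rho|\le C\varepsilon(j-i)+CE.
\end{equation}

\begin{lemma}\label{lem:flat}
There is $\varepsilon_0>0$ with the following property. Let the initial configuration be $(\varepsilon,E,s)$-flat around $0$, with $\varepsilon\le\varepsilon_0$ and $1\le E\le\varepsilon_0s$. Then with overwhelming probability in $s$, for all $\tau\in[s/2,s]$ and $s'\in[s^{9/16},s^{3/4}]$, the configuration at time $\tau$ is
\[
\bigl(\varepsilon+C\sqrt{E/s},\ (s')^{0.95},\ s'\bigr)\text{-flat around }0.
\]
\end{lemma}

\begin{proof}
By \eqref{flatlin}, Proposition \ref{prop:micro} applies with $L=s$. We work on the good event. Let $|i|\le Ks^{3/4}$ and $P=h(i,\tau)$. Choose $j$ to maximize $G_m(d)$ among the vectors $d=h(j,0)-P\in\K_m$.

As $\varepsilon_0\to0$ and $s\to\infty$, the rescaled initial profile tends to the linear one of slope $\rho$. By the proof of Theorem \ref{thm:shape} and by Corollary \ref{cor:const}, $d/\tau$ then tends to $J-\lambda_m\rho$, uniformly on the good event. So for small $\varepsilon_0$ and large $s$, all arguments of $G_m$ below, divided by $s$, lie in a fixed compact subset of the interior of $\K_m$. In particular, the Hessian of $G_m$ there is $O(1/s)$.

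Let $z$ be the minimizer for $d$. Put $k=\lceil\sqrt{Es}\rceil$ and $\Delta=h(j+k,0)-h(j,0)$. If $z>z_m+\varepsilon$, then maximality and flatness give
\[
0\ge G_m(d+\Delta)-G_m(d)\ge\ell_m(z;\Delta)-CE\ge R^{-2}(z-z_m-\varepsilon)k-CE.
\]
Using $j-k$ in the same way, we conclude that $|z-z_m|\le\varepsilon':=\varepsilon+C\sqrt{E/s}$.

Now let $P'=h(i',\tau)$ with $|i'|\le Ks^{3/4}$. Property (b) for $P$ and property (c) for $P'$ give
\[
-2s^{0.51}\le G_m(d)-G_m(d+P-P')\le\ell_m(z;P'-P)+Cs^{1/2}.
\]
For $i'>i$, this implies $\ell_m(z_m+\varepsilon';P'-P)\ge-3s^{0.51}$. For $i'<i$, it implies $\ell_m(z_m-\varepsilon';P-P')\le3s^{0.51}$. Finally, $3s^{0.51}\le(s')^{0.95}$ for large $s$.
\end{proof}

\begin{proposition}\label{prop:limits}
Assume \eqref{init}. Let $\HH$ be differentiable at $(x,t)$, $t>0$, with $\partial_x\HH(x,t)=\rho$, and let $i_L/L\to x$. Then every limit point $\nu$ of the laws of the configuration at time $Lt$, seen from $i_L$, is regular.
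\end{proposition}

\begin{proof}
Stationarity follows from Lemma \ref{lem:time} and the Feller property.

By Theorem \ref{thm:shape} and differentiability, we can choose $s_L\to\infty$ with $s_L=o(L)$ so that the following holds for each fixed $i$. With probability tending to one, the configuration at time $Lt-s_L$ is $(0,o(s_L),s_L)$-flat around $i_L+i$.

Fix a large $s$ and put $s^{(k)}=s^{(4/3)^k}$. One of these scales lies in $[s_L^{9/16},s_L^{3/4}]$. Apply Lemma \ref{lem:flat} at time $Lt-s_L$, and then successively at the times $Lt-s^{(k)}$ with decreasing $k\ge1$. The increments of $\varepsilon$ sum to at most $o(1)+C\sum_{k\ge1}(s^{(k)})^{-1/40}$. The failure probabilities are summable as well. Hence the event that
\begin{equation}\label{sflat}
\text{at all times in $[Lt-s,Lt]$, the configuration is $(s^{-1/40},s^{0.95},s)$-flat around $i_L+i$}
\end{equation}
has, in the limit $L\to\infty$, overwhelming probability in $s$, uniformly in $i$. With \eqref{flatlin}, this gives \eqref{R1}.

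For \eqref{R2}, first note that if a word contains $\varpi$ as a subsequence, then swaps inside this word can produce $\varpi$ as a block. Indeed, call a letter lying between the chosen letters $a$ and $a-1$ large if it is at least $a$, and small otherwise. The rightmost large letter can move right past the last chosen letter. Once no large letters remain, the leftmost small letter can move left past the first chosen letter.

Now choose $\lfloor\sqrt s/(2C_1)\rfloor$ sites in the middle half of $i_L+[i,i+s]$, at mutual distances about $C_1\sqrt s$, where $C_1$ is a large constant. By \eqref{sflat} at scale $\sqrt s$, we may condition on a configuration at time $Lt-\sqrt s$ which is flat at this scale around each of them. For one such site, iterate Lemma \ref{lem:flat} down to a large but bounded scale. With probability at least $1/2$, the configuration at time $Lt-1$ is flat at that scale. By \eqref{flatlin}, it then contains $\varpi$ as a subsequence within a bounded distance of the site. So with probability bounded below, $\varpi$ occurs there at time $Lt$.

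Up to an event of exponentially small probability in $\sqrt s$, each of these occurrences is determined by the clocks within distance $C_1\sqrt s/3$ of its site. These sets of clocks are independent, and \eqref{R2} follows.
\end{proof}

\subsection{Gibbs measures}

\begin{definition}
A measure $\nu$ is \emph{Gibbs} if $\varpi$ almost surely occurs infinitely often in both directions, and for each $i$ the ratio
\[
\nu(\varpi w\varpi\text{ starts at }i)\big/\Psi(w)
\]
does not change when the letters of $w$ are permuted.
\end{definition}

Applying the definition to longer words and using \eqref{mult}, we see that it still holds after intersecting with any event that depends only on the sites outside $\varpi w\varpi$. For a translation invariant measure, invariant events coincide almost surely with tail events. So the ergodic components of a translation invariant Gibbs measure are Gibbs.

\begin{proposition}\label{prop:gibbs}
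There is at most one translation invariant ergodic Gibbs measure with densities $\rho$. Under it, conditionally on an occurrence of $\varpi$ at a given place, the words between consecutive occurrences of $\varpi$ are independent. Their common law is
\begin{equation}\label{block}
q(w)=\Psi(w)\prod_{c=0}^n\gamma_c^{\,\#\{\text{letters $c$ in }\varpi w\}},\qquad w\text{ not containing }\varpi,
\end{equation}
for some $\gamma_0,\dots,\gamma_n>0$.
\end{proposition}

\begin{proof}
By \eqref{mult}, the sequence of blocks is exchangeable. It is also ergodic, so it is i.i.d.\ by de Finetti's theorem. For an arbitrary word $w$, write $\nu(\varpi w\varpi)=\nu(\varpi)\Psi(w)F(k)$, where $k\in\Z^{n+1}$ counts the letters of $\varpi w$. Independence and \eqref{mult} give $F(k+k')=F(k)F(k')$. All densities are positive, so $F(k)>0$ for some $k$ with arbitrarily large coordinates, and hence for all $k$. Thus $F$ extends to a positive character of $\Z^{n+1}$, which gives \eqref{block}.

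Take two such measures, with data $(q,\gamma)$ and $(q',\gamma')$. Under either, the mean vector of letter counts of $\varpi w$ is a finite positive multiple of $\rho$. So the relative entropy of $q$ with respect to $q'$ is a positive multiple of $\sum_c\rho_c\log(\gamma_c/\gamma_c')$, and that of $q'$ with respect to $q$ is a negative multiple of the same sum. Both are nonnegative, so $q=q'$.
\end{proof}

\subsection{Uniqueness of regular measures}

The next proof adapts the entropy method of Holley--Stroock \cite{HS}.

\begin{proposition}\label{prop:unique}
Every regular measure $\nu$ is translation invariant, ergodic, and Gibbs.
\end{proposition}

\begin{proof}
Let $\Lambda=[-M,M]$. The marginal of $\nu$ on $\Lambda$ is stationary for a finite Markov chain with two kinds of transitions $\eta\to\eta'$. The bulk transitions are the swaps inside $\Lambda$; denote their rates by $r(\eta,\eta')$ and their generator by $\mathsf L$. The boundary transitions change the first or the last letter. Their rates $r_\nu(\eta,\eta')\le R$ are the rates \eqref{rates} multiplied by the conditional probability, given $\eta$, of the required letter just outside $\Lambda$.

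The function $\Theta(p,p')=p\log(p/p')-p+p'$ is convex and homogeneous, and hence subadditive. It is at least $(\sqrt p-\sqrt{p'})^2$. For a positive function $\mathsf m$ of $\eta$, put $f=\nu/\mathsf m$. Stationarity applied to $\log f$ on the support of $\nu$ gives
\begin{equation}\label{diss}
\mathcal D_{\mathsf m}:=\sum_{\text{bulk}}r(\eta,\eta')\,\mathsf m(\eta)\,\Theta\bigl(f(\eta),f(\eta')\bigr)
=\sum_\eta(\mathsf m\mathsf L)(\eta)f(\eta)+\sum_{\text{boundary}}\nu(\eta)\,r_\nu(\eta,\eta')\log\frac{f(\eta')}{f(\eta)}.
\end{equation}

\smallskip\noindent\textbf{Step 1.}
We show that $\mathcal D_\Psi\le C$, uniformly in $M$. The ring $\varpi\eta\varpi0n$ has stationary weight $\Psi(\eta)$, and only a bounded number of its bonds are not inside $\eta$. Its balance equation therefore gives $\Psi\mathsf L\le C\Psi$. This bounds the first sum on the right side of \eqref{diss}. In the second sum, use
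\[
\log\frac{f(\eta')}{f(\eta)}\le\frac{\nu(\eta')}{\nu(\eta)}+\log\frac{\Psi(\eta)}{\Psi(\eta')}.
\]
The first term contributes at most $2nR$. By \eqref{mult}, the second is bounded by a polynomial in the distance from the changed letter to the nearest occurrence of $\varpi$ in $\Lambda$ not containing it (or in $M$, if there is none). Its expectation is bounded by \eqref{R2}.

\smallskip\noindent\textbf{Step 2.}
Let $w'$ be obtained from $w$ by swapping a descent, and place $\varpi w\varpi$ anywhere in $\Lambda$. By \eqref{mult} and subadditivity, the corresponding bond contributes to $\mathcal D_\Psi$ at least a positive constant times
\begin{equation}\label{defect}
\Theta\Bigl(\nu(\varpi w\varpi),\ \frac{\Psi(w)}{\Psi(w')}\,\nu(\varpi w'\varpi)\Bigr).
\end{equation}
If $\nu$ is translation invariant, Step 1 forces \eqref{defect} to vanish, so $\nu$ is Gibbs. By \eqref{R1}, all its ergodic components have densities $\rho$. So $\nu$ is the unique measure of Proposition \ref{prop:gibbs}.

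For general $\nu$, any limit of averages of its translates over growing intervals is translation invariant and regular. Hence the measure of Proposition \ref{prop:gibbs} exists and is regular. Call it $\mu$. All such averages converge to $\mu$. Since $\mu$ is ergodic, the frequency of any word in a growing interval converges in $\nu$-probability to its probability under $\mu$.

\smallskip\noindent\textbf{Step 3.}
We show that the relative entropy $\mathcal E_M$ of $\nu$ with respect to $\mu$ on $\Lambda$ is $o(M)$. Let $\mathsf s$ be the entropy per site of $\mu$. The quantity $-\log\mu(\eta)$ is the sum of $-\log q(w)$ over the complete blocks in $\Lambda$, plus boundary terms. By \eqref{mult} and \eqref{block}, each term is bounded by a polynomial in the length of its complete or incomplete block. So \eqref{R2} gives uniform integrability, and Step 2 gives
\begin{equation}\label{energy}
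-\E_\nu\log\mu(\eta)=\mathsf s\,|\Lambda|+o(M).
\end{equation}

To bound the entropy of $\nu$ from below, fix $k$ and cut $\Lambda$ into intervals $B$ of length $k$, discarding a remainder. The \emph{middle word} of $B$ is the word between the first and the last occurrence of $\varpi$ in $B$; it is empty if there are fewer than two. Let $\sigma_B$ record the configuration in $B$ up to permutations of the middle word. Under $\mu$, given $\sigma_B$, the law of the middle word is proportional to $\Psi$. Denote its entropy by $\mathsf S(\sigma_B)$. The entropy of $\sigma_B$ under $\mu$ is $O(\log k)$, because the two outer words have bounded mean length. So $\E_\mu\mathsf S(\sigma_B)\ge k\,\mathsf s-O(\log k)$.

Under $\nu$, condition on $\sigma_B$ and on the configuration in $\Lambda\setminus B$. The possible middle words are connected by swaps. By the Poincar\'e inequality on this finite set, the mean squared Hellinger distance between the conditional law and the law proportional to $\Psi$ is at most $C_k$ times the contribution of the bonds of $B$ to $\mathcal D_\Psi$. By Step 1, these contributions have a bounded sum. By the chain rule and Step 2, the entropy of $\nu$ on $\Lambda$ is therefore at least
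\[
\sum_B\E_\nu\mathsf S(\sigma_B)-o(M)\ge\bigl(\mathsf s-O(k^{-1}\log k)\bigr)|\Lambda|-o(M).
\]
Combining this with \eqref{energy} and letting $k\to\infty$, we get $\mathcal E_M=o(M)$.

\smallskip\noindent\textbf{Step 4.}
Use \eqref{diss} with $\mathsf m=\mu$. Since $\mu$ is stationary, the first sum on the right equals $-\sum_{\text{boundary}}\mu(\eta)r_\mu(\eta,\eta')(f(\eta')-f(\eta))$. For $X>0$ we have $r_\nu\log X-r_\mu(X-1)\le\Theta(r_\nu,r_\mu)$. Together with the chain rule, this gives
\[
\mathcal D_\mu\le\sum_{\text{boundary}}\nu(\eta)\,\Theta\bigl(r_\nu(\eta,\eta'),r_\mu(\eta,\eta')\bigr)\le2R\,(\mathcal E_{M+1}-\mathcal E_M).
\]
By Step 3, the right side tends to zero along a subsequence. Since $\mu$ is Gibbs, the lower bound \eqref{defect} also holds for $\mathcal D_\mu$. So \eqref{defect} vanishes at every position, and $\nu$ is Gibbs.

\smallskip\noindent\textbf{Step 5.}
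It remains to prove translation invariance. For any $w$, the words $\varpi\varpi\,w\,\varpi0\varpi$ and $\varpi0\varpi\,w\,\varpi\varpi$ have the same probability of filling a given interval. In the second one, $w$ is shifted by one site. Let $g$ be a local function, and $g'$ its shift by one site to the right. For all large $j,j'$, summing over $w$ gives
\[
\E_\nu\bigl[\mathbf 1_{\varpi\varpi\text{ starts at }-j}\;g\;\mathbf 1_{\varpi0\varpi\text{ ends at }j'}\bigr]
=\E_\nu\bigl[\mathbf 1_{\varpi0\varpi\text{ starts at }-j}\;g'\;\mathbf 1_{\varpi\varpi\text{ ends at }j'}\bigr].
\]
Average over $j,j'\in[M,2M]$ and let $M\to\infty$. By Step 2, on both sides the indicators produce the factor $\mu(\varpi\varpi)\mu(\varpi0\varpi)>0$. Hence $\E_\nu g=\E_\nu g'$, and $\nu=\mu$.
\end{proof}

\subsection{Local statistics and classification}

\begin{theorem}\label{thm:local}
For every positive probability vector $\rho$, there is a unique translation invariant ergodic Gibbs measure $\mu_\rho$ with densities $\rho$. It has the renewal structure \eqref{block} and is stationary for the process \eqref{rates}.

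Assume \eqref{init} with all $H_c$ strictly increasing. Let $\HH$ be differentiable at $(x,t)$, $t>0$, with $\partial_x\HH(x,t)=\rho$, and let $i_L/L\to x$. Then the configuration at time $Lt$ seen from $i_L$ converges in law to $\mu_\rho$.
\end{theorem}

\begin{proof}
Limit points exist by compactness. They are regular by Proposition \ref{prop:limits}. By Propositions \ref{prop:unique} and \ref{prop:gibbs}, they all equal the unique ergodic Gibbs measure with densities $\rho$. By Corollary \ref{cor:const}, every positive $\rho$ arises in this way.
\end{proof}

If some entries of $\rho$ vanish, let $\mu_\rho$ be the corresponding measure for the process on the remaining colors, whose rates again have the form \eqref{rates}. When at most two colors remain, it is the product measure.

\begin{corollary}\label{cor:class}
Let $\rho$ be positive. From any initial configuration with $h(i,0)/i\to\rho$ as $i\to\pm\infty$, the process converges in law to $\mu_\rho$. So $\mu_\rho$ is the only stationary measure supported on such configurations. Its currents are $J(\rho)$. Moreover, every translation invariant stationary measure is a mixture of the measures $\mu_\rho$ over all probability vectors $\rho$.
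\end{corollary}

\begin{proof}
For the convergence, apply Theorem \ref{thm:local} with $H(y)=\rho y$ and $(x,t)=(0,1)$. The currents are given by Theorem \ref{thm:shape} and Corollary \ref{cor:const}, since the number of swaps at a bond is dominated by a Poisson variable.

Under a translation invariant measure, almost every configuration has equal densities $\rho$ at $\pm\infty$, and the colors of density zero are absent. So the process started from it converges to $\mu_\rho$. When only two colors are present, this is the convergence theorem for TASEP \cite{BM}. A stationary measure equals its own limit, and hence is a mixture of the $\mu_\rho$.
\end{proof}

\end{document}
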